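\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\dem}[1]{\paragraph{Proof#1:}}
\def\enddem{\hfill$\square$\vskip 3mm}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\Fp{{\bf F}_p}
\def\Gm{{\bf G}_m}
\def\n{{\bf n}}
\def\w{{\bf w}}
\def\e{{\bf e}}
\def\bS{{\bf S}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\kbar{{\bar k}}
\def\Br{{\rm Br\,}}
\def\Hur{{\rm Hur}}
\def\Conf{{\rm Conf}}
\def\Aut{{\rm Aut}}
\def\GL{{\rm GL}}

\title{Local-global principles for homogeneous spaces with arbitrary
stabilizers over global function fields of large characteristic}
\author{Claude}
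\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.} Let $G$ be a reductive group over a global field of
characteristic $p>0$. If $p$ exceeds a constant depending only on $\dim G$,
we show that the Brauer-Manin obstruction accounts for every failure of the
Hasse principle and of weak approximation on every homogeneous space of $G$.
The stabilizers may be disconnected, non-reductive and non-smooth. The proof
reduces the problem to finite gerbes of bounded order, and then counts points
on twisted Hurwitz spaces.

\section{Introduction}

Let $K$ be a global function field of characteristic $p$, whose field of
constants $k$ has $q$ elements. Let $X$ be a homogeneous space of a reductive
$K$-group $G$. We want to describe the closure $\overline{X(K)}$ of $X(K)$ in
$X(K_\Omega)=\prod_v X(K_v)$, and in particular to decide whether it is empty.
Write $B(X)$ for the group of classes in $\Br X$ that have order prime to $p$
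and vanish on $X(K_v)$ for almost all $v$. By reciprocity, $\overline{X(K)}$
lies in the set $X(K_\Omega)^{B(X)}$ of points orthogonal to $B(X)$.

Over number fields, the case of connected stabilizers was settled by Borovoi
\cite{Bor}. Over $K$, Demarche and Harari (\cite{DH}, Theorems 2.5 and 4.1)
treated smooth connected reductive stabilizers, and \DJ onlagi\'c has since
studied commutative affine groups \cite{Don1} and pseudo-reductive bands
\cite{Don2}. Disconnected stabilizers are harder, because they bring in the
inverse Galois problem. Over number fields, supersolvable and solvable finite
stabilizers are handled in \cite{HW} and \cite{Dem}, and transcendental Brauer
classes can obstruct the Hasse principle \cite{Lin}. For affine varieties over
$K$ there is also the theorem of Harari and Voloch \cite{HV}. It uses
infinitely many $p$-torsion classes, with no condition on their ramification,
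and so does not describe $\overline{X(K)}$ in terms of unramified classes.

\smallskip

Here we remove all hypotheses on the stabilizers. Our main result
(Theorem~\ref{main}) is that {\it for every $d$ there is a constant $p_0(d)$
such that
$$\overline{X(K)}=X(K_\Omega)^{B(X)}$$
whenever $\dim G\le d$ and $p>p_0(d)$.} The constant does not depend on the
genus of $K$, on the places of bad reduction, on the local conditions, or on
the number of components of the stabilizers. If $G$ is semisimple and simply
connected and the stabilizers are \'etale of order $N$, it is enough that
$p>N$ and $q\ge(2N)^{8N^2}$.

\smallskip

The proof has three parts.

\begin{itemize}
\item Theorem~\ref{top} computes the low-degree homology of twisted Hurwitz
spaces, in a range that does not depend on the base surface. The method comes
from Ellenberg, Venkatesh and Westerland \cite{EVW}. We use all conjugacy
classes at once, so that generation of the group is automatic; this idea
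appears in Tietz's work \cite{Tie}. Landesman and Levy \cite{LL1}, \cite{LL2}
have proved much more general theorems of this kind. We quote from them only
the stable homology for a disc, and prove the version we need with explicit
constants.

\item Theorem~\ref{finite} deals with finite gerbes, which need not have a
rational point. We adapt the lifting invariant of \cite{FV} and \cite{Woo} to
gerbes with local conditions. The Brauer-Manin condition then gives a
component of the Hurwitz space defined over $k$, and a point count finishes
the argument. For neutral gerbes, the link between such counts and Brauer
groups belongs to the programme of Loughran and Santens on Malle's conjecture
\cite{LS}, and we claim no priority for that special case.

\item Sections~\ref{good} and~\ref{general} reduce an arbitrary stabilizer to
a finite group whose order is bounded in terms of $\dim G$. This uses
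$p$-curvature, the Lang isogeny and the Larsen-Pink theorem \cite{LP}. The last
step, from tori to their torsion subgroups, follows \cite{CGR} and \cite{DLA}.
\end{itemize}

We do not treat strong approximation, and we have not been able to remove the
bound on $p$ (see Remark~\ref{last}).

\bigskip

{\bf Notation and conventions.}

\medskip

Reductive and semisimple groups are smooth and connected. A homogeneous space
of $G$ is a $K$-variety with a $G$-action that becomes isomorphic to $G/H$
over a separable closure $K^s$, for some closed subgroup scheme $H$. The letter
$\Sigma$ denotes a finite set of places, and
$\cX(K_\Sigma)=\prod_{v\in\Sigma}\cX(K_v)$. We identify $\Br K_v$ with
$\Q/\Z$. Cohomology of group schemes is fppf cohomology.

A {\it gerbe} over $K$ is an algebraic stack of finite type that is an fppf
gerbe with affine stabilizers, for instance $[G\backslash X]$. It is smooth, so
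it has a $K^s$-point. A Galois-stable normal subgroup scheme $H'$ of the
stabilizer of such a point defines a quotient gerbe $\cG/H'$ (\cite{AOV},
Appendix A). The morphism $\cG\to\cG/H'$ is smooth, and its fibres are gerbes
whose stabilizers are forms of $H'$.

For an algebraic stack $\cX$ of finite type with affine diagonal, the set
$\cX(K_v)$ of isomorphism classes has a natural topology. Morphisms induce
continuous maps, and smooth morphisms induce open maps (\cite{Ces1},
Corollary 2.7 and Proposition 2.9).

\section{Hurwitz spaces of a surface with boundary}\label{hurwitz}

In this section homology has rational coefficients. Let $F$ be a finite group
of order $N\ge2$. Put $c=F-\{1\}$, and let $\bar c$ be the set of conjugacy
classes in $c$. Set
$$\widetilde F=\langle\, [x],\ x\in c \ \mid\ [x][y][x]^{-1}=[xyx^{-1}]\,\rangle,
\qquad Z=\ker[\widetilde F\to F].$$
The group $Z$ is central and finitely generated. By Schur's theorem, the
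abelianization map $\widetilde F\to\Z^{\bar c}$ has finite kernel. The kernel
of $Z\to\Z^{\bar c}$ is a quotient of $H_2(F,\Z)$, so it is killed by $N$. The
cokernel is also killed by $N$, since $[x]^N\in Z$.

Let $S$ be a compact connected oriented surface with non-empty boundary and
first Betti number $r$. Let $\underline F$ be a locally constant sheaf of
groups on $S$, with fibre $F$ at a point $o\in\partial S$. Let $\xi$ be an
$\underline F$-torsor on $\partial S$, trivialized at $o$. The non-trivial
conjugacy classes in the fibres of $\underline F$ form a finite covering
$S'\to S$. We call its components {\it colours}, and write $\Lambda$ for the
set of colours. Let $L$ be the group of coinvariants of $\pi_1(S,o)$ on $Z$.
By the above, the natural map
\begin{equation}\label{deg}
\deg:L\to\Z^\Lambda
\end{equation}
has finite kernel killed by a power of $N$, and its image contains
$N\Z^\Lambda$.

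For $\n=(n_\lambda)\in\Z_{\ge0}^\Lambda$, let $\Conf_\n$ be the space of finite
subsets of the interior of $S'$ that inject into $S$ and have $n_\lambda$ points
of colour $\lambda$. It is a connected manifold. Let $\Hur$ be the space of
triples consisting of a finite set $D$ in the interior of $S$, an
$\underline F$-torsor on $S-D$ with non-trivial monodromy at each point of $D$,
and an isomorphism of this torsor with $\xi$ over $\partial S$. Local monodromy
lifts $D$ to $S'$. Thus $\Hur=\coprod\Hur_\n$, where $\Hur_\n$ is a finite
covering of $\Conf_\n$.

Let $R$ be the monoid of words in $c$ modulo the braid moves
$(x,y)\mapsto(xyx^{-1},x)$. A word with product $1$ is central in $R$. It acts
on $\Hur$ by inserting, near $o$, a small disc with the corresponding branch
points. Let $\omega$ be the word made of one block $(x,\dots,x)$ of length $N$
for each $x\in c$, and let $\w\in\Z^\Lambda$ be its degree. Then
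$R[\omega^{-1}]=\widetilde F$, so $Z$ acts on the set
$$\Pi=\pi_0(\Hur)[\omega^{-1}],$$
which has a degree map to $\Z^\Lambda$. We compare vectors coordinatewise and
put $|\n|=\sum n_\lambda$. Note that $|\w|=N(N-1)$.

\begin{theo}\label{top}
a) If $\n\ge4(i+2)\w$, then $H_i(Y)\to H_i(\Conf_\n)$ is an isomorphism for
every component $Y$ of $\Hur_\n$.

b) The set $\Pi$ is non-empty, and $Z$ acts transitively on it through $L$. For
$\n\ge8\w$, the components of $\Hur_\n$ correspond bijectively to the elements
of $\Pi$ of degree $\n$.

c) The sum of the Betti numbers of $\Hur_\n$ is at most $(2N)^{|\n|+r}$.
\end{theo}

\subsection{Homological stability}

We need a variant of the arc complexes of \cite{HaW}. The finger move in the
proof below is also used in \cite{BFMWZ}.

Consider a compact connected surface with a finite non-empty set of base points
on its boundary, and finitely many interior marked points, among them
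$P_1,\dots,P_n$. For each $j$, fix a non-empty set of homotopy classes of paths
from base points to $P_j$; {\it these homotopies may cross the marked points}.
An embedded arc is {\it admissible} if it lies in one of these classes and its
interior avoids the marked points. Every class contains such an arc, as one sees
by pushing $P_j$ along a loop. Let $W$ be the simplicial complex whose vertices
are the isotopy classes of admissible arcs. A set of vertices spans a simplex if
the arcs end at distinct points and can be made disjoint away from the base
points.

\begin{lem}\label{arcs}
If $n\ge2d+3$, then $\widetilde H_d(W)=0$.
\end{lem}

\dem{} We use induction on $d$, for all such data at once. The case $d=-1$ is
clear. Cutting the surface along a tree that meets the boundary in a single base
point changes neither its connectedness nor its fundamental group. So the cut
surface carries data of the same type.

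Let $z$ be a $d$-cycle, with its arcs in pairwise minimal position. Suppose a
vertex $a$ of $z$ ends at $P_1$. The link of $a$ in $z$ is a $(d-1)$-cycle for
the surface cut along $a$. By induction it bounds a chain $y$ there. Adding
$\pm\partial(a*y)$ to $z$ removes $a$ and creates no arc ending at $P_1$. We may
therefore assume that no arc of $z$ ends at $P_1$.

Now choose an admissible arc $a$ to $P_1$, in general position. If $a$ meets no
arc of $z$, then $z$ bounds the cone $a*z$. Otherwise, let $b$ be the arc of $z$
that crosses $a$ nearest to $P_1$, and let $a'$ be the segment of $a$ from that
crossing to $P_1$. Push $b$ along $a'$ and across $P_1$. The resulting arc $b'$
is admissible, meets $a$ once less, and has no new crossing with the other arcs.
Replacing $b$ by $b'$ gives a cycle $z'$.

The link of $b$ in $z$ is a $(d-1)$-cycle for the surface cut along $b\cup a'$,
which still contains $n-2$ of the points $P_j$. So it bounds a chain $y$ there,
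and $z-z'=\pm\partial(b*y-b'*y)$. We conclude by induction on the number of
crossings.
\enddem

\begin{prop}\label{stab}
The map $\omega:H_i(\Hur_\n)\to H_i(\Hur_{\n+\w})$ is an isomorphism for
$\n\ge4(i+2)\w$.
\end{prop}

\dem{} Let $J\subset\partial S$ be a small open interval with endpoint $o$.
Define $\Hur^+$ like $\Hur$, but with the boundary isomorphism given only over
$\partial S-J$. It contains $\Hur$ as a union of components, so it suffices to
treat $\Hur^+$.

For $x\in c$, gluing along $J$ a rectangle with one branch point of monodromy
$x$ defines a map $s_x:\Hur^+\to\Hur^+$. We insert $\omega$ on the other side of
$o$, so that this insertion commutes with the $s_x$. Let $E_{i,\n}$ be the
$i$-th homology of the cone of $\omega:\Hur^+_\n\to\Hur^+_{\n+\w}$. The $s_x$
make $H_i(\Hur^+)$ and $\bigoplus_\n E_{i,\n}$ into $R$-modules. On
$H_i(\Hur^+)$ the element $\omega\in R$ acts as the insertion does. The long
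exact sequence therefore shows that $\omega^2$ kills $E_{i,\n}$.

It is enough to prove, by induction on $i$, that
\begin{equation}\label{vanish}
E_{i,\n}=0\quad\hbox{for }\n\ge4(i+1)\w.
\end{equation}

Fix a class $\kappa\in\bar c$ of colour $\lambda$, and let $\e\in\Z^\Lambda$ be
the corresponding basis vector. Choose a base point in $J$. Call an arc from it
to a branch point admissible if the local monodromy, transported along the arc,
lies in $\kappa$. This depends only on the homotopy class of the arc in $S$, and
every branch point of colour $\lambda$ has an admissible arc. The augmented
chain complexes of the resulting complexes $W$ form a complex of local systems on
$\Hur^+_\n$, with systems of $l$ arcs in degree $l$. By Lemma~\ref{arcs}, it is
exact in degrees $\le i$ if $n_\lambda\ge2i+1$.

The covering of $\Hur^+_\n$ that parametrizes systems of $l$ arcs is homotopy
equivalent to $\kappa^l\times\Hur^+_{\n-l\e}$: order the arcs at the base point,
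and pull their endpoints back into a rectangle along $J$. Passing to cones, we
get a spectral sequence
$$E^1_{l,j}=\Q[\kappa^l]\otimes E_{j,\n-l\e}\qquad(l,j\ge0),$$
whose abutment vanishes in degrees $\le i$ if $n_\lambda\ge2i+1$. The
differential $E^1_{1,i}\to E^1_{0,i}$ is given by the $s_x$.

Suppose $\n\ge(4i+1)\w$. For $2\le l\le i+1$ we have
$\n-l\e\ge4(i+2-l)\w$, since $w_\lambda\ge2$. So $E^1_{l,i+1-l}=0$ by
induction, and hence
$$E_{i,\n}=\sum_{x\in\kappa}s_xE_{i,\n-\e}.$$

Now let $\n\ge4(i+1)\w$, and apply this identity $3N|\kappa|$ times for each
class $\kappa$. We find that $E_{i,\n}$ is spanned by the images of words $u$
having $3N|\kappa|$ letters in each class $\kappa$. We claim that $\omega^2$
divides every such $u$, which proves (\ref{vanish}).

As long as a word has more than $N|\kappa|$ letters in $\kappa$, some
$y\in\kappa$ occurs $N$ times, and braid moves split off a block $(y,\dots,y)$
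of length $N$. The remaining letters still meet every class. They therefore
generate $F$, because a finite group is not the union of the conjugates of a
proper subgroup. Since the block has product $1$, moving it around one of the
remaining letters conjugates the block by that letter and changes nothing else.
So $y$ can be replaced by any element of $\kappa$. We can do this $2|\kappa|$
times for each $\kappa$, which proves the claim.
\enddem

\subsection{The stable homology}

Let $Bc$ be the rack space of $c$ \cite{FRS}. It has one $l$-cube for each
$(x_1,\dots,x_l)\in c^l$. The two $j$-th faces are obtained by deleting $x_j$,
with or without first conjugating $x_1,\dots,x_{j-1}$ by $x_j$. Its fundamental
group is $\widetilde F$. Define $B\bar c$ in the same way, with trivial
conjugation; its fundamental group is $\Z^{\bar c}$.

\begin{lem}\label{rack}
The map between the universal coverings of $Bc$ and $B\bar c$ is an isomorphism
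on homology. Deck transformations act trivially on this homology.
\end{lem}

\dem{} The cubes of the universal covering of $Bc$ are the $(g;x)$ with
$g\in\widetilde F$ and $x\in c^l$. The product $(g;x)(h;y)=(gh;x^h,y)$ makes it
a connected topological monoid \cite{Cla}. Deck transformations are left
translations, so they are homotopic to the identity. The same holds for
$B\bar c$.

The map $H_*(Bc)\to H_*(B\bar c)$ is an isomorphism by \cite{EG}, Theorem 4.2.
So is $H_*(\widetilde F)\to H_*(\Z^{\bar c})$, the kernel of
$\widetilde F\to\Z^{\bar c}$ being finite. Zeeman's comparison theorem, applied
to the two Cartan-Leray spectral sequences, gives the result.
\enddem

\dem{ of Theorem~\ref{top}} We use the following case of the results of
Landesman and Levy (\cite{LL1}, \S1.4): {\it if $S$ is a disc and all coordinates
of $\n$ are large enough in terms of $j$, then every component of $\Hur_\n$ maps
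to $\Conf_\n$ by an isomorphism on $H_j$.} Their theorem concerns connected
covers, but here connectedness is automatic because all classes occur.

The coloured configuration spaces of a disc form a homotopy commutative monoid.
After inverting $\omega$, its homology is $\Q[\Z^{\bar c}]\otimes V_*$ for a
graded vector space $V_*$. Adding a point anywhere near the boundary acts on the
first factor only.

Choose $r$ disjoint arcs, away from $o$, that cut $S$ into a disc. The locus in
$\Hur$ where exactly $l$ branch points lie on these arcs is a submanifold of
codimension $l$ with trivial normal bundle.

Consider a thin strip around one arc that carries $l'$ branch points. A torsor
on the punctured strip, identified with $\xi$ at both ends, is described by an
element of $F\times c^{l'}$: the holonomy along the left side, and the local
monodromies. Pushing a point off the arc to the right deletes its monodromy.
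Pushing it to the left also multiplies the holonomy by it, and conjugates the
monodromies on one side of it. So these data are the cubes of the connected
covering of $Bc$ with group $F$. Let $B$ be the product of these coverings over
the $r$ arcs.

For a cube $\sigma$ of $B$, let $\Hur_\sigma$ be the Hurwitz space of the
complementary disc, with the boundary torsor given by $\xi$ and $\sigma$. The
stratification gives a spectral sequence
$$E^1_{l,j}=\bigoplus_{\dim\sigma=l}H_j(\Hur_\sigma)\Longrightarrow H_{l+j}(\Hur),$$
in which $d^1$ is the alternating sum of the maps that push a point off an arc.

Now invert $\omega$. The set $\Pi_\sigma=\pi_0(\Hur_\sigma)[\omega^{-1}]$ is a
fibre of $\widetilde F\to F$, hence a $Z$-torsor. The face maps are
$Z$-equivariant, so the sets $\Pi_\sigma$ define a covering $B'\to B$. By the
case of the disc, $H_j(\Hur_\sigma)[\omega^{-1}]=\Q[\Pi_\sigma]\otimes V_j$.
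Therefore
$$E^2_{l,j}=H_l(B')\otimes V_j.$$
In particular $\Pi=\pi_0(B')$, and the spectral sequence is a direct sum over
$\Pi$. The same construction for $\coprod\Conf_\n$ gives a covering $\bar B'$ of
$(B\bar c)^r$ with fibre $\Z^{\bar c}$, and a spectral sequence with
$E^2_{l,j}=H_l(\bar B')\otimes V_j$.

The map $B'\to\bar B'$ lies over $(Bc)^r\to(B\bar c)^r$ and is finite-to-one on
vertices. So on each component of $B'$ it induces a map $\Gamma\to\bar\Gamma$ of
fundamental groups with finite kernel and with image of finite index. As
$\bar\Gamma$ is a finitely generated abelian group,
$H_*(\Gamma)\simeq H_*(\bar\Gamma)$. By Lemma~\ref{rack}, each component of $B'$
has the same homology as the component of $\bar B'$ below it.

Comparing the two spectral sequences, we see that the map in a) becomes an
isomorphism after inverting $\omega$. By Proposition~\ref{stab} it is injective
in the stated range. It is surjective by transfer. This proves a).

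Since $B$ is connected, $Z$ acts transitively on $\pi_0(B')$. Carrying an
inserted disc along a loop $\gamma$ in $S-D$ replaces its word by its image under
$\gamma$, up to an inner automorphism of $F$. Inner automorphisms act trivially
on $Z$, so the action factors through $L$. The rest of b) is
Proposition~\ref{stab} for $i=0$.

For c), put $m=|\n|$. The arcs, together with the Fox-Neuwirth cells of the
disc, cut the space of $m$-point subsets of the interior of $S$ into at most
$2^{m+r}$ open cells. The manifold $\Hur_\n$ covers this space with degree at
most $N^{m+r}$. This bounds its cohomology with compact support, and Poincar\'e
duality gives c).
\enddem

\section{Finite gerbes}\label{gerbes}

\begin{theo}\label{finite}
Let $\cF$ be a gerbe over $K$ with \'etale stabilizers of order $N$. Assume that
$p>N$ and $q\ge(2N)^{8N^2}$. For every large enough $\Sigma$, there is a finite
subgroup $B\subset H^2(\cF,\Gm)$ of order prime to $p$ such that:

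a) the elements of $B$ vanish on $\cF(K_v)$ for all $v\notin\Sigma$;

b) if $(x_v)\in\cF(K_\Sigma)$ satisfies $\sum_{v\in\Sigma}\alpha(x_v)=0$ for all
$\alpha\in B$, then $(x_v)$ comes from $\cF(K)$.
\end{theo}

We may assume $N\ge2$. Let $C$ be the smooth projective curve with function
field $K$. Take $\Sigma$ with at least three elements, and such that $\cF$
extends to a finite \'etale gerbe over $U=C-\Sigma$. This gerbe corresponds to an
extension
$$1\to F\to\pi\to\pi_1(U)\to1.$$
Let $\bar\pi\subset\pi$ be the preimage of $\pi_1(U_\kbar)$. Since $U$ is
affine, $\pi_1(U_\kbar)$ is projective and $\pi_1(U)$ has cohomological
dimension at most $2$. Since $p>N$, the order of $\Aut(F)$ is prime to $p$.

We keep the notation $\widetilde F$ and $Z$ of section~\ref{hurwitz}, and set
$L=Z_{\bar\pi}$ and $\Lambda=\bar c/\bar\pi$. Let $a$ be a power of $N$ that
kills the kernel of (\ref{deg}). That kernel is the torsion subgroup of $L$, so
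\begin{equation}\label{inj}
L\to\Z^\Lambda\times L/aL\quad\hbox{is injective.}
\end{equation}
Put $A=L/aNL$, and let $F'$ be the quotient of $\widetilde F$ by
$\ker[Z\to A]$. It is a central extension of $F$ by $A$. Fix a generator $\zeta$
of $\widehat\Z'(1)=\varprojlim_{p\nmid m}\mu_m(\kbar)$.

\subsection{The Brauer classes}

Let $u$ be the cyclotomic character. For $\sigma\in\pi$, the formula
\begin{equation}\label{twist}
\sigma\cdot[x]=\big[(\sigma x\sigma^{-1})^{1/u(\sigma)}\big]^{u(\sigma)}
\end{equation}
respects the defining relations. It defines an action of $\pi$ on
$\widetilde F/aNZ$, hence on $F'$. This action lifts conjugation on $F$, and $F$
acts by the inner automorphisms of $F'$. Thus $F'\to\pi$ is a crossed module
with kernel $A$ and cokernel $\pi_1(U)$.

Choose a continuous set-theoretic section of $\pi\to\pi_1(U)$, and lift its
factor set to $F'$. The failure of associativity is a $3$-cocycle with values in
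$A$. As $H^3(\pi_1(U),A)=0$, the lift can be corrected to a factor set. We obtain
an extension
$$1\to A\to\pi'\to\pi\to1$$
in which the preimage of $F$ is $F'$, and conjugation on $F'$ is given by
(\ref{twist}). Let $\cF'\to\cF$ be the corresponding morphism of gerbes over
$U$.

The action on $A$ factors through ${\rm Gal}(\kbar/k)$. For each equivariant
homomorphism $\chi:A\to\kbar^\times$, let $\alpha_\chi\in H^2(\cF,\Gm)$ be the
image of the class of $\pi'$ under $\chi$. We take for $B$ the group of these
classes.

\dem{ of Theorem~\ref{finite} a)} Let $v\notin\Sigma$. A point of $\cF(K_v)$ is
a homomorphism ${\rm Gal}(K_v^s/K_v)\to\pi$ over $\pi_1(U)$. It maps inertia
into $F$, so it is tame. Let $x\in F$ and $\sigma\in\pi$ be the images of a
generator of tame inertia and of a Frobenius element. Then
$\sigma x\sigma^{-1}=x^{q_v}$, where $q_v=u(\sigma)$ is the cardinality of the
residue field. By (\ref{twist}) we have $\sigma\cdot[x]=[x]^{q_v}$, with the
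convention $[1]=1$. So $[x]$ and any lift of $\sigma$ define a lift of the
homomorphism to $\pi'$. Hence every $\alpha_\chi$ vanishes at the point.
\enddem

From now on we fix $(x_v)$ as in b). For a $\kbar$-point $\bar v$ of $C$ above
$v\in\Sigma$, let $K_{\bar v}$ be the completion of $\kbar(C)$ at $\bar v$. The
isomorphism classes of lifts of $x_v$ to $\cF'$ over $K_{\bar v}$ form a torsor
$\cT_{\bar v}$ under $H^1(K_{\bar v},A)=A(-1)$. Let $\cT$ be the sum of all these
torsors. It is an $A(-1)$-torsor with a compatible action of
${\rm Gal}(\kbar/k)$.

\begin{lem}\label{fixed}
The torsor $\cT$ has a Galois-fixed point.
\end{lem}

\dem{} Under the isomorphism $H^2(K_v,A)\simeq H^1(k(v),A(-1))$, the obstruction
to lifting $x_v$ corresponds to the class of $\cT_{\bar v}$, up to a universal
sign. For roots of unity in place of $A$, this isomorphism followed by evaluation
at Frobenius is the local invariant.

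The class $[\cT]\in H^1(k,A(-1))$ is the sum over $v$ of the corestrictions of
these classes, and corestriction preserves the value at Frobenius. Hence
$$\chi_*[\cT]=\pm\sum_{v\in\Sigma}\alpha_\chi(x_v)=0
\quad\hbox{in }H^1(k,\Q/\Z)=\Q/\Z.$$
The group $H^1(k,A(-1))$ is the group of Frobenius coinvariants of $A(-1)$, and
the $\chi$ are all its characters. So $[\cT]=0$.
\enddem

\subsection{The Hurwitz scheme}

The conjugacy classes of non-trivial homomorphisms $\widehat\Z'(1)\to F$ form a
finite \'etale cover $U'\to U$. Its set of geometric components is $\Lambda$,
which thus carries a Galois action fixing $\w$.

Let $\Conf$ be the $k$-scheme of finite \'etale divisors on $U'$ that embed into
$U$. Let $\Hur$ be the functor of triples $(D,s,\iota)$, where $D$ is a finite
\'etale divisor on $U$, where $s$ is a section of $\cF$ over $U-D$ ramified at
every point of $D$, and where $\iota$ is a family of isomorphisms $s\simeq x_v$
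over the punctured formal discs at the $v\in\Sigma$. These triples have no
automorphisms, and a point of $\Hur(k)$ gives the point of $\cF(K)$ that we want.

Choose a splitting of $\pi'$ over $\pi_1(U_\kbar)$. It identifies sections of
$\cF_\kbar$ and $\cF'_\kbar$ with torsors under finite \'etale group schemes
$\underline F$ and $\underline F'$ on $U_\kbar$. Their monodromy factors through
$\Aut(F)$. So all covers involved have monodromy groups of order prime to $p$.
Such covers, and isomorphisms between them over punctured discs, deform and
specialize uniquely with their branch divisors (\cite{SGA1}, XIII). As for the
usual Hurwitz schemes, it follows that $\Hur$ is finite \'etale over $\Conf$.
This can be checked over $\kbar$.

Lift $(C,\Sigma)_\kbar$ to the ring of Witt vectors of $\kbar$. For the same
reason, $\underline F$, $\underline F'$, the torsors $x_v$ and the finite \'etale
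morphism $\Hur\to\Conf$ all lift. The complex points of the lift are the spaces
of section~\ref{hurwitz}.

The scheme of ordered configurations on the lift of $U$ is the complement of a
relative normal crossing divisor in a smooth proper scheme, namely a fibre of the
forgetful map between moduli spaces of stable pointed curves. Over a henselian
discrete valuation ring of generic characteristic zero, a finite \'etale cover of
such a complement has the same $\ell$-adic cohomology in both geometric fibres,
compatibly with finite group actions (\cite{EVW}, Proposition 7.7). Taking
invariants under the symmetric group, we see that {\it Theorem~\ref{top} holds
for the components and the $\ell$-adic cohomology of $\Hur_\kbar$.}

\begin{prop}\label{comp}
There is a Galois-invariant $\n\in\Z^\Lambda$ such that, for every large enough
multiple $t$ of $a$, the scheme $\Hur_{\n+t\w}$ has a geometrically connected
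component defined over $k$.
\end{prop}

\dem{} Call a homomorphism $\widehat\Z'(1)\to F'$ {\it standard} if it sends
$\zeta$ to some $[x]$. Every non-trivial homomorphism to $F$ has a unique
standard lift. By (\ref{twist}), the set of standard homomorphisms is stable
under $\pi'$, acting on both source and target.

Let $(D,s,\iota)\in\Hur(\kbar)$. The section $s$ lifts to $\cF'$, because
$H^2(U_\kbar-D,A)=0$. The residue map
$H^1(U_\kbar-D,A)\to\bigoplus_DA(-1)$ is onto, so we can choose the lift to have
standard local monodromy along $D$. Through $\iota$, this lift gives an element
of each $\cT_{\bar v}$, hence an element of $\cT$. Two such lifts differ by a
class in $H^1(U_\kbar,A)$, and the residues of this class add up to zero. We have
thus defined a Galois-equivariant map
$$\theta:\Hur(\kbar)\to\cT.$$

The same construction applies over the Witt vectors and over ${\bf C}$, and it is
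compatible with specialization. Over ${\bf C}$ it is locally constant. Inserting a
word $(x_1,\dots,x_l)$ with product $1$ translates $\theta$ by
$[x_1]\cdots[x_l]\in A$, where $A$ is identified with $A(-1)$ by means of
$\zeta^{\pm1}$. Hence we get an $L$-equivariant map
$(\deg,\theta):\Pi\to\Z^\Lambda\times\cT$. By Theorem~\ref{top} b) and
(\ref{inj}), the map $\theta$ is onto, and a component of degree $\ge8\w$ is
determined by its degree and its image in $\cT/aA$.

Let $\tau\in\cT$ be Galois-fixed (Lemma~\ref{fixed}). Choose an element of $\Pi$
with invariants $(\n',\tau)$. After applying a power of $\omega^{aN}$, we may
assume it is an actual component. Its Frobenius conjugate has the same invariant
$\tau$, so the two differ by an element of $aNL$. Hence $\n'$ is Galois-invariant
modulo $aN$.

Since Galois permutes the coordinates, there is an invariant $\n$ with
$\n-\n'\in aN\Z^\Lambda\subset\deg(aL)$. For every large multiple $t$ of $a$,
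there is therefore exactly one component of degree $\n+t\w$ with
$\theta\equiv\tau$ modulo $aA$. By uniqueness it is Galois-stable.
\enddem

\dem{ of Theorem~\ref{finite} b)} Let $Y$ be the component given by
Proposition~\ref{comp}, and put $Y_0=\Conf_{\n+t\w}$. Both are smooth of
dimension $m=tN(N-1)+O(1)$. Here and below, implied constants may depend on
everything except $t$.

By Theorem~\ref{top} a), the map $Y\to Y_0$ is an isomorphism on $H^i$ for
$i\le t/4-O(1)$. The cohomology $H^i$ of a smooth variety has weights $\ge i$
\cite{Del1}. The trace formula, Poincar\'e duality and Theorem~\ref{top} c) give
$$|\#Y(k)-\#Y_0(k)|\ll(2N)^mq^{m-t/8}\ll q^m(2N)^{-tN}.$$

To bound $\#Y_0(k)$ from below, choose on each connected component of $U'$ a
single closed point, of the degree $e$ prescribed by $\n+t\w$. This degree is a
multiple of the number of geometric components, so there are $\gg q^e/e$ choices.
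Only $O(q^{e/2})$ of them have an image of smaller degree in $U$, and only $O(1)$
have the same image as a point already chosen. Hence $\#Y_0(k)\gg q^m/t^N$. It
follows that $Y(k)\ne\emptyset$ for large $t$.
\enddem

\begin{cor}\label{grunwald}
Let $F$ be a constant finite group of order $N$. If $p>N$ and
$q\ge(2N)^{8N^2}$, then $H^1(K,F)\to\prod_{v\in\Sigma}H^1(K_v,F)$ is onto for
every $\Sigma$.
\end{cor}

\dem{} Enlarge $\Sigma$, and take $\pi'=F'\rtimes\pi_1(U)$. Here $\pi_1(U)$ acts
through the cyclotomic character, which is unramified everywhere. The proof of a)
then shows that $B$ vanishes at all places.
\enddem

\section{Gerbes without obstruction}\label{good}

\begin{defi}
{\rm A $K$-stack $\cX$ is {\it unobstructed} if $\cX(K)$ is non-empty and is
dense in $\cX(K_\Sigma)$ for every $\Sigma$.}
\end{defi}

Torsors under quasi-trivial tori are unobstructed. So are torsors under
semisimple simply connected groups: they are trivial by \cite{Har}, Satz A, and
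these groups satisfy weak approximation by \cite{Pra}.

\begin{lem}\label{fib}
Let $f:\cX\to\cY$ be a smooth morphism whose fibres over $\cY(K)$ are
unobstructed. Then the closure of $\cX(K)$ in $\cX(K_\Sigma)$ is the preimage of
the closure of $\cY(K)$. If $\cY$ is unobstructed, so is $\cX$.
\end{lem}

\dem{} Let $O$ be an open neighbourhood of a point in this preimage. The open set
$f(O)$ contains some $y\in\cY(K)$. The preimage of $O$ in $\cX_y(K_\Sigma)$ is
open and non-empty, so it contains a $K$-point. The other assertions are clear.
\enddem

\begin{prop}\label{smooth}
A gerbe $\cG$ is unobstructed if its stabilizer over $K^s$ is of one of the
following types:

a) smooth and unipotent, not necessarily connected;

b) semisimple;

c) a finite perfect central extension of a product of simple groups of Lie type
in characteristic $p$, where $p\ge5$.
\end{prop}

\dem{} a) Using the derived series, $p$-th powers and Lemma~\ref{fib}, we may
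assume that $\cG$ is banded by a smooth commutative $K$-group $A$ killed by $p$.
Over a finite extension, $A$ embeds in a vector group. By Weil restriction, it
embeds in a vector group $V$ over $K$. The quotient $V/A$ is split unipotent, so
$H^2(K,A)=0$ and $\cG=BA$. The map $V/A\to BA$ is onto on $K_v$-points, and $V/A$
is an affine space.

\smallskip

b) Let $H$ be a semisimple group with fundamental group $\mu_H$. Over $K$ and
over each $K_v$, the map $H^1(H)\to H^2(\mu_H)$ is bijective (\cite{DH},
Proposition 2.1).

The quotient of $\cG$ by the centre $\mu$ of its stabilizers is neutral, being
$BH_0$ for the quasi-split adjoint form $H_0$. The obstruction to lifting its
base point lies in $H^2(K,\mu)$. Changing the point changes the obstruction by
the coboundary $H^1(K,H_0)\to H^2(K,\mu)$. This coboundary is onto, by the
bijection above and the vanishing of $H^3(K,-)$ on finite groups of
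multiplicative type. So $\cG=BH$ for some $H$.

Finally, $H^2(K,\mu_H)\to\prod_{v\in\Sigma}H^2(K_v,\mu_H)$ is onto. This follows
from the Poitou-Tate sequence \cite{Ces2}, by correcting at one place outside
$\Sigma$.

\smallskip

c) We use the known Schur multipliers and automorphism groups of the groups of
Lie type (\cite{GLS}, \S\S2.5 and 6.1). For $p\ge5$ they show that the stabilizer
is $E=\bS(\Fp)/E_1$, where $\bS$ is a semisimple simply connected $\Fp$-group and
$E_1$ is central. They also show that every automorphism of $E$ comes from a
unique $\Fp$-automorphism of $\bS$. Field automorphisms are included, because
$\bS$ is a product of Weil restrictions to $\Fp$.

The gerbe $\cG$ is given by an extension $\pi$ of ${\rm Gal}(K^s/K)$ by $E$, and
$\pi$ acts semilinearly on $\bS/E_1$. The extension
$((\bS/E_1)(K^s)\rtimes\pi)/E$ defines a gerbe $\cG^+$ of type b), with a smooth
morphism $\cG\to\cG^+$. Let $Y$ be the fibre over $x\in\cG^+(K)$, and let $H$ be
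the simply connected cover of $\Aut(x)$. By Lemma~\ref{fib}, it suffices to give
$Y$ the structure of an $H$-torsor.

A point of $Y(K^s)$ identifies $H_{K^s}$ with $\bS_{K^s}$, up to an
$\Fp$-automorphism. It therefore defines an isomorphism $H^{(p)}\to H$ over
$K^s$. This gives a Galois-equivariant map $\phi:Y\to{\rm Isom}(H^{(p)},H)$.

Over $K^s$ we have $Y=\bS/\bS(\Fp)$, and $\phi(g)$ is conjugation by
$g\,{\rm Fr}(g)^{-1}$. By Lang's theorem, $\phi$ is thus identified with the
isogeny $\bS\to\bS^{\rm ad}$. The group $H$ acts on ${\rm Isom}(H^{(p)},H)$ by
composition. Over $K^s$ this action lifts to $Y$, as left translation on $\bS$.
The lift is unique because $H$ is smooth and connected, so it is defined over
$K$. It makes $Y$ an $H$-torsor.
\enddem

\begin{prop}\label{frob}
Let $\cG$ be a gerbe whose stabilizers are killed by Frobenius and act faithfully
on a vector bundle $V$ on $\cG$ of rank less than $p$. Then $\cG$ is
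unobstructed.
\end{prop}

\dem{} Write $K_1=K^{1/p}=K(\tau)$ and $\partial=d/d\tau$. A torsor under a group
killed by Frobenius acquires a unique point after adjoining all $p$-th roots to
the base field. By Galois descent, a $K^s$-point of $\cG$ therefore gives a point
$x\in\cG(K_1)$. Moreover every point of $\cG(K_v)$ becomes isomorphic to $x$ over
$K_1\otimes_KK_v$.

A {\it connection} on $x$ is a family of $\partial$-connections on the fibres at
$x$ of the vector bundles on $\cG$, functorial and compatible with tensor
products. Connections exist over $K^s$. So they form an affine space $E$ over $K$,
under the $K$-vector space
$\mathfrak g={\rm Lie}\,\Aut(x)\subset{\rm End}_{K_1}(V_x)$. The $p$-curvature
$\nabla^p$ of a connection $\nabla$ lies in $\mathfrak g$.

Let $E_0\subset E$ be the subscheme where $\nabla^p=0$. For such a connection,
taking horizontal sections is a fibre functor, by Cartier descent. Tannaka duality
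\cite{Del2} thus gives a morphism $E_0\to\cG$. By the first paragraph it is onto
on $K_v$-points. It suffices to show that $E_0$ is unobstructed.

Given $\nabla_v\in E_0(K_v)$ for $v\in\Sigma$, where $\Sigma$ may be empty,
choose $\nabla\in E(K)$ close to them. Then $\psi=\nabla^p$ is small at $\Sigma$.
Let $\mathfrak c\subset\mathfrak g$ be the $K$-span of the $\psi^{p^i}$, $i\ge0$.
Its elements commute with each other and with $\nabla$. By Jacobson's formula,
$\nabla+f$ lies in $E_0$ if $f\in\mathfrak c\otimes_KK_1$ satisfies
\begin{equation}\label{curv}
f^p+\partial^{p-1}f=-\psi.
\end{equation}
For $f=\tau^{p-1}y$ with $y\in\mathfrak c\otimes_KK_v$, this reads
$y=\psi+\tau^{p(p-1)}y^p$. Iteration gives a small solution at each $v\in\Sigma$.
So it is enough to prove that the $K$-scheme defined by (\ref{curv}) is
unobstructed.

The traces of the powers of $\psi$ on $V_x$ are killed by $\partial$. As
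$\dim V_x<p$, the characteristic polynomial of $\psi$ has coefficients in $K$, and
splits over a Galois extension $M/K$ of degree prime to $p$. The left side of
(\ref{curv}) is additive, so the average of the conjugates of a solution over $M$
is a solution over $K$. We may therefore assume $M=K$.

Write the Jordan decomposition as $\psi=s+\nu$, so that $\nu^p=0$. The eigenvalues
of $s$ are roots of a separable additive polynomial, so $s$ lies in the span
$\mathfrak t$ of the $s^{p^i}$ with $i\ge1$. Hence
$\mathfrak c=\mathfrak t\oplus K\nu$, and (\ref{curv}) splits accordingly. If
$\nu\ne0$, the $\nu$-component is the equation $\partial^{p-1}y=-1$, which defines
an affine space.

A suitable subset of the eigenvalue functions $\chi_j$ gives coordinates on
$\mathfrak t$, compatible with $p$-th powers. In these coordinates the remaining
equations are
$$y^p+\partial^{p-1}y=-\chi_j(s).$$
The generalized eigenspace belonging to $\chi_j$ is $\nabla$-stable, of some
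dimension $m<p$. Write the connection on its determinant as $\partial+b$. Its
$p$-curvature is $b^p+\partial^{p-1}b=m\chi_j(s)$. By Cartier's theorem, the
solutions are therefore the elements $-b/m+\partial g/g$ with $g\in K_1^\times$,
and likewise over each $K_v$. We conclude by weak approximation in $K_1$.
\enddem

\section{Hasse principle and weak approximation}\label{general}

\begin{theo}\label{main}
Let $X$ be a homogeneous space of a reductive $K$-group $G$. Then $X(K)$ is dense
in $X(K_\Omega)^{B(X)}$ in each of the following cases:
\begin{enumerate}
\item $G$ is semisimple and simply connected, the stabilizers are \'etale of order
$N<p$, and $q\ge(2N)^{8N^2}$;
\item the stabilizers are arbitrary, $\dim G\le d$ and $p>p_0(d)$, where $p_0(d)$
depends only on $d$.
\end{enumerate}
In particular, $X$ then has a rational point if and only if
$X(K_\Omega)^{B(X)}\ne\emptyset$.
\end{theo}

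We begin with two lemmas. The first is the analogue of a theorem of Harari
\cite{Ha}.

\begin{lem}\label{open}
Let $X$ be a smooth integral $K$-variety and $X^\circ$ a dense open subset. Then
$B(X)=B(X^\circ)$.
\end{lem}

\dem{} Suppose $\alpha\in B(X^\circ)$ has a non-zero residue $\rho$ along a prime
divisor of $X$. Spread out over an open subset of $C$, and shrink the model so
that this divisor becomes a $k$-smooth divisor $\Delta$, outside which $\alpha$ is
defined.

By the Lang-Weil estimates, for infinitely many $m$ a positive proportion of the
closed points of degree $m$ on $\Delta$ have a Frobenius element on which
$\rho\ne0$. The proportion of those whose image $v\in C$ has degree less than $m$
tends to $0$. Through each of the other points there passes an
$\mathcal O_v$-point transversal to $\Delta$, and the value of $\alpha$ on it is
$\pm\rho({\rm Frob})\ne0$. This happens for infinitely many $v$, a contradiction.

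By purity, $\alpha\in\Br X$. As $X^\circ(K_v)$ is dense in $X(K_v)$, we get
$\alpha\in B(X)$.
\enddem

The second lemma rests on \cite{LP}, Theorem 0.2: {\it there is a constant
$J=J(n)$ such that every finite subgroup $\Gamma$ of $\GL_n$ in characteristic $p$
has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$, where $\Gamma_3$ is
a $p$-group, $\Gamma_2/\Gamma_3$ is abelian of order prime to $p$,
$\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic
$p$, and $[\Gamma:\Gamma_1]\le J$.} Below, ``bounded'' means bounded in terms of
$n$ alone.

\begin{lem}\label{structure}
Let $H\subset\GL_n(\bar K)$ be a closed subgroup with no non-trivial normal
unipotent subgroup, and suppose $p>\max(n,J,3)$. Let $H^{\rm ss}$ be the derived
group of $H^0$. There are canonically defined normal subgroups $E$ and $Z$ of $H$,
centralizing $H^0$ and each other, such that:

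a) $E$ is trivial or as in Proposition~\ref{smooth} c);

b) $Z$ is diagonalizable;

c) $H^{\rm ss}EZ$ has bounded index in $H$.
\end{lem}

\dem{} The group $H^0$ is reductive. Let $T$ be its radical, and let $H_1$ be the
centralizer of $H^0$ in $H$. The finite group $H/H^0H_1$ acts faithfully on the
based root datum of $H^0$, so its order is bounded by Minkowski's theorem.

The torus $T$ is central and of finite index in $H_1$. Since it is divisible, we
have $H_1=T\Gamma$ for a finite subgroup $\Gamma$, to which we apply \cite{LP}.
The largest normal $p$-subgroup of $H_1$ is normal in $H$, hence trivial. So
$\Gamma_3=1$.

Let $E$ be the subgroup generated by the elements of $p$-power order in $H_1$.
These elements lie in $\Gamma$, because $H_1/\Gamma$ is a torus. They lie in
$\Gamma_1$, because $p>J$. They centralize $\Gamma_2$, because they permute its at
most $n$ weights and $p>n$. Thus $E$ is a central extension of
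$\Gamma_1/\Gamma_2$ by a group of order prime to $p$. Being generated by
$p$-elements, it is perfect.

Let $H_2$ be the centralizer of $E$ in $H_1$. As $\Gamma_1/\Gamma_2$ has trivial
centre, $H_2\cap T\Gamma_1=T\Gamma_2$. This is a diagonalizable normal subgroup of
$H_2$, of index at most $J$. Let $Z$ be the subgroup generated by the $J!$-th
powers in $H_2$. Then $T\subset Z\subset T\Gamma_2$ and
$[T\Gamma_2:Z]\le(J!)^n$. Since $\Gamma_1=E\Gamma_2$, this gives c).
\enddem

\dem{ of Theorem~\ref{main}} In case 1, the fibres of $X\to[G\backslash X]$ are
unobstructed. The result follows from Theorem~\ref{finite} and Lemma~\ref{fib},
because the classes in $B$ pull back to $B(X)$.

In case 2, we build a chain of smooth morphisms with unobstructed fibres, starting
from $X$ and ending with a gerbe that is close to a finite gerbe of bounded order.

\smallskip

{\it Step 1: passing to a gerbe.} Let $G^{\rm sc}$ be the simply connected cover of
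the derived group of $G$. Let $R$ be the radical of $G$, with splitting field
$K'$. The norm map gives a surjection
$G'=G^{\rm sc}\times{\rm Res}_{K'/K}R_{K'}\to G$. The fibres of
$X\to\cG=[G'\backslash X]$ are $G'$-torsors, so they are unobstructed.

The dimension of $G'$ is bounded in terms of $d$, and so is the degree of some
extension that splits it. Hence $G'$ has a faithful $K$-representation of
dimension $n=n(d)$. It gives a vector bundle $V$ of rank $n$ on $\cG$, on which
the stabilizers act faithfully. We assume $p>\max(n,J,3)$.

\smallskip

{\it Step 2: removing the non-reduced structure.} Divide $\cG$ by the kernel of
Frobenius of its stabilizers. The fibres are unobstructed by
Proposition~\ref{frob}, and the Frobenius pull-back of $V$ is a faithful bundle of
rank $n$ on the quotient. We can therefore repeat this operation.

After $m$ repetitions, the stabilizer $H$ of a $K^s$-point has been replaced by its
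image in $H^{(p^m)}$. For large $m$ this image is smooth. Moreover, any given
finite family of reduced subgroups of $H_{\bar K}$ becomes defined over $K^s$. So
we may assume that $H$ is smooth and that the subgroups used below are defined over
$K^s$. Being canonical, they are also Galois-stable.

\smallskip

{\it Step 3: removing the unipotent and perfect parts.} Divide by the largest
smooth normal unipotent subgroup of $H$, connected or not. Replace $V$ by its
graded bundle for the filtration by successive invariants under this subgroup. The
new stabilizer is as in Lemma~\ref{structure}. Divide next by $H^{\rm ss}$, and
then by the image of $E$. In all three cases the fibres are unobstructed, by
Proposition~\ref{smooth}. Call the resulting gerbe $\cG_1$.

The image $D$ of $Z$ is normal in the stabilizer of $\cG_1$, and $\cF=\cG_1/D$ is
a finite \'etale gerbe of bounded order. We view $D$ as a group of multiplicative
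type over $\cF$, and $\cG_1$ as a class $\eta\in H^2(\cF,D)$.

The weights of $Z$ on $V$ form a finite \'etale cover $\mathcal W\to\cF$ of degree
at most $n$. Let $\Delta\subset\mathfrak S_n$ be its monodromy group. The weights
generate the character group $\widehat Z$. So $\widehat D\subset\widehat Z$ is a
$\Delta$-module generated by at most $n$ elements.

The determinants of the weight spaces form a line bundle on
$\cG_1\times_\cF\mathcal W$, because $H^{\rm ss}E$ is perfect. They therefore
define a homomorphism $D\to T_0={\rm Res}_{\mathcal W/\cF}\Gm$ that kills $\eta$.
The image of $\widehat T_0\to\widehat D$ contains $n!\,\widehat D$.

\smallskip

{\it Step 4: replacing $D$ by a torus.} Choose a surjection
$\Z[\Delta]^n\to\widehat D$ with kernel $M$. Embed $M$ in the free module
$\Z[\Delta]\otimes M$ by the norm element; the cokernel is torsion-free. Pushing
out and dualizing, we get an exact sequence over $\cF$
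$$1\to D\to T\to Q\to1,$$
where $T$ is a torus of bounded dimension whose monodromy factors through
$\Delta$, and $Q$ is a quasi-trivial torus.

Let $\eta'\in H^2(\cF,T)$ be the image of $\eta$, and let $\cG_2$ be the
corresponding gerbe. The fibres of $\cG_1\to\cG_2$ are torsors under quasi-trivial
tori. By Lemma~\ref{fib}, {\it the closure of $X(K)$ in $X(K_\Sigma)$ is the
preimage of the closure of $\cG_2(K)$, for every $\Sigma$.}

\smallskip

{\it Step 5: a finite gerbe of bounded order.} After multiplication by $n!$, the
map $\widehat T\to\widehat D$ lifts to a $\Z$-linear map
$\widehat T\to\widehat T_0$. Summing the $\Delta$-conjugates of this lift, we see
that $(n!)^2$ times the map $D\to T$ factors through $T_0$. So $e=(n!)^2$ kills
$\eta'$, and $\eta'$ comes from $H^2(\cF,T[e])$.

Such a lift, and its image in $H^2(\cF,T[e\,n!])$, define finite \'etale gerbes
with morphisms
$$\cF_1\to\cF_2\to\cG_2.$$
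Consider a point of $\cG_2$ over any field. The fibre of $\cF_1$ over it is a
torsor under the torus $T/T[e]\simeq T$. The class of the fibre of $\cF_2$ is $n!$
times the class of this torsor. It is therefore zero, because the torus is split by
an extension of degree dividing $n!$. Applying this to the generic point of $X$, we
find a dense open subset $X^\circ$ on which $X\to\cG_2$ lifts to a morphism
$X^\circ\to\cF_2$.

The order $N$ of the stabilizers of $\cF_2$ is bounded. We choose
$p_0(d)\ge\max(n,J,3)$ larger than the resulting bound for $(2N)^{8N^2}$, so that
Theorem~\ref{finite} applies to $\cF_2$.

\smallskip

{\it Step 6: conclusion.} Let $(x_v)\in X(K_\Omega)^{B(X)}$, and let $\Sigma$ be
large. The finite group $B$ of Theorem~\ref{finite} pulls back to $B(X^\circ)$,
which equals $B(X)$ by Lemma~\ref{open}. By continuity, these classes vanish on
$X(K_v)$ for $v\notin\Sigma$. Hence $\sum_{v\in\Sigma}\alpha(x_v)=0$ for all
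$\alpha\in B$.

Since $B$ is finite, we can move the $x_v$ with $v\in\Sigma$ into $X^\circ(K_v)$,
by an arbitrarily small amount, while keeping these equalities. By
Theorem~\ref{finite} b), the image of the new point in $\cF_2(K_\Sigma)$ comes from
$\cF_2(K)$. Its image in $\cG_2(K_\Sigma)$ thus comes from $\cG_2(K)$. By Step 4,
the new point lies in the closure of $X(K)$ in $X(K_\Sigma)$, and therefore so does
$(x_v)_{v\in\Sigma}$.
\enddem

\begin{rema}\label{last}
{\rm One would like to have Theorem~\ref{main} over every global function field,
with $p$-primary Brauer classes allowed. We do not prove this. The main obstacle is
the point count in section~\ref{gerbes}, which needs $q$ to dominate the growth of
the Betti numbers. Removing the bound on $q$ from Corollary~\ref{grunwald} alone
would realize every finite group of order less than $p$ as a Galois group over
$\Fp(t)$, by prescribing a Frobenius element in each conjugacy class. We have made
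no attempt to optimize $p_0(d)$.}
\end{rema}

\begin{thebibliography}{BFMWZ}

\bibitem[AOV]{AOV} D. Abramovich, M. Olsson, A. Vistoli: {\it Tame stacks in
positive characteristic}, Ann. Inst. Fourier {\bf 58} (2008).

\bibitem[Bor]{Bor} M. Borovoi: {\it The Brauer-Manin obstructions for homogeneous
spaces with connected or abelian stabilizer}, J. reine angew. Math. {\bf 473}
(1996).

\bibitem[BFMWZ]{BFMWZ} K.-U. Bux, M. Fluch, M. Marschler, S. Witzel, M. Zaremsky:
{\it The braided Thompson's groups are of type $F_\infty$}, J. reine angew. Math.
{\bf 718} (2016).

\bibitem[Ces1]{Ces1} K. \v Cesnavi\v cius: {\it Topology on cohomology of local
fields}, Forum Math. Sigma {\bf 3} (2015).

\bibitem[Ces2]{Ces2} K. \v Cesnavi\v cius: {\it Poitou-Tate without restrictions
on the order}, Math. Res. Lett. {\bf 22} (2015).

\bibitem[CGR]{CGR} V. Chernousov, P. Gille, Z. Reichstein: {\it Reduction of
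structure for torsors over semilocal rings}, Manuscripta Math. {\bf 126} (2008).

\bibitem[Cla]{Cla} F. Clauwens: {\it The algebra of rack and quandle cohomology},
J. Knot Theory Ramifications {\bf 20} (2011).

\bibitem[Del1]{Del1} P. Deligne: {\it La conjecture de Weil II}, Publ. Math.
IH\'ES {\bf 52} (1980).

\bibitem[Del2]{Del2} P. Deligne: {\it Cat\'egories tannakiennes}, The Grothendieck
Festschrift II, Birkh\"auser (1990).

\bibitem[DH]{DH} C. Demarche, D. Harari: {\it Local-global principles for
homogeneous spaces of reductive groups over global function fields},
arXiv:2107.08906.

\bibitem[DLA]{DLA} C. Demarche, G. Lucchini Arteche: {\it Le principe de Hasse pour
les espaces homog\`enes : r\'eduction au cas des stabilisateurs finis}, Compos.
Math. {\bf 155} (2019).

\bibitem[Dem]{Dem} J. L. Demeio: {\it Solvable descent and the Grunwald problem for
solvable groups}, arXiv:2604.18099.

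\bibitem[Don1]{Don1} A. \DJ onlagi\'c: {\it Brauer-Manin obstructions for
homogeneous spaces of commutative affine algebraic groups over global fields},
arXiv:2410.12127.

\bibitem[Don2]{Don2} A. \DJ onlagi\'c: {\it Separable pseudo-reductive bands with
applications to rational points}, arXiv:2510.12973.

\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh, C. Westerland: {\it Homological
stability for Hurwitz spaces and the Cohen-Lenstra conjecture over function
fields}, Ann. of Math. {\bf 183} (2016).

\bibitem[EG]{EG} P. Etingof, M. Gra\~na: {\it On rack cohomology}, J. Pure Appl.
Algebra {\bf 177} (2003).

\bibitem[FRS]{FRS} R. Fenn, C. Rourke, B. Sanderson: {\it The rack space}, Trans.
Amer. Math. Soc. {\bf 359} (2007).

\bibitem[FV]{FV} M. Fried, H. V\"olklein: {\it The inverse Galois problem and
rational points on moduli spaces}, Math. Ann. {\bf 290} (1991).

\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons, R. Solomon: {\it The classification of
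the finite simple groups, Number 3}, Amer. Math. Soc. (1998).

\bibitem[Ha]{Ha} D. Harari: {\it M\'ethode des fibrations et obstruction de Manin},
Duke Math. J. {\bf 75} (1994).

\bibitem[HV]{HV} D. Harari, J. F. Voloch: {\it Descent obstructions and
Brauer-Manin obstruction in positive characteristic}, J. Inst. Math. Jussieu
{\bf 12} (2013).

\bibitem[Har]{Har} G. Harder: {\it \"Uber die Galoiskohomologie halbeinfacher
algebraischer Gruppen III}, J. reine angew. Math. {\bf 274/275} (1975).

\bibitem[HW]{HW} Y. Harpaz, O. Wittenberg: {\it Z\'ero-cycles sur les espaces
homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. {\bf 33} (2020).

\bibitem[HaW]{HaW} A. Hatcher, N. Wahl: {\it Stabilization for mapping class groups
of 3-manifolds}, Duke Math. J. {\bf 155} (2010).

\bibitem[LL1]{LL1} A. Landesman, I. Levy: {\it Homological stability for Hurwitz
spaces and applications}, preprint (2025).

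\bibitem[LL2]{LL2} A. Landesman, I. Levy: {\it The stable homology of Hurwitz
modules and asymptotic BKLPR moments}, preprint (2025).

\bibitem[LP]{LP} M. Larsen, R. Pink: {\it Finite subgroups of algebraic groups},
J. Amer. Math. Soc. {\bf 24} (2011).

\bibitem[Lin]{Lin} Nguyen Manh Linh: {\it Homogeneous spaces with transcendental
Brauer-Manin obstruction to the Hasse principle}, arXiv:2606.09214.

\bibitem[LS]{LS} D. Loughran, T. Santens: {\it The leading constant in Malle's
conjecture}, arXiv:2606.04983.

\bibitem[Pra]{Pra} G. Prasad: {\it Strong approximation for semi-simple groups over
function fields}, Ann. of Math. {\bf 105} (1977).

\bibitem[SGA1]{SGA1} A. Grothendieck: {\it Rev\^etements \'etales et groupe
fondamental}, Lecture Notes in Math. {\bf 224}, Springer (1971).

\bibitem[Tie]{Tie} J. F. Tietz: {\it Plant complexes and homological stability for
Hurwitz spaces}, preprint (2016).

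\bibitem[Woo]{Woo} M. M. Wood: {\it An algebraic lifting invariant of Ellenberg,
Venkatesh, and Westerland}, Res. Math. Sci. {\bf 8} (2021).

\end{thebibliography}
\end{document}
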